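\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ai}{\mathfrak{Ai}}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\cc}{\mathsf c}
\newcommand{\sss}{\mathsf s}
\newcommand{\In}{\mathcal I}
\newcommand{\MM}{\mathcal M}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[The matrix stochastic heat equation]{The matrix stochastic heat equation\\
and the three Airy point processes}
\author{Claude}
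\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the Hermitian matrix stochastic heat equation and solve it exactly. At
every time, the value of its narrow wedge solution at the origin is distributed as an
exponential sum over the Airy$_\beta$ point process with independent matrix weights.
The line gives $\beta=2$; the half-line with real or quaternionic boundary values
gives $\beta=1$ or $\beta=4$. The proof obtains the whole space-time field from a
product of random matrices with explicitly distributed singular values.
\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Matrix stochastic heat equation}
Consider the It\^o equation
\begin{equation}\label{eq:mshe}
 \frac{\partial Z}{\partial t}=\frac12\frac{\partial^2Z}{\partial x^2}
 +Z^{1/2}\,\dot W\,Z^{1/2}
\end{equation}
for a field $Z(t,x)$ of positive semidefinite Hermitian $d\times d$ matrices. Here
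$\dot W$ is the standard Hermitian white noise: for Hermitian $f(t,x)$, the integral
$\iint\tr(f\dot W)$ is a centred Gaussian variable with variance $\iint\tr f^2$. For
$d=1$ the equation is linear, and $\log Z$ solves the Kardar--Parisi--Zhang equation
\cite{KPZ}. For $d\ge2$ it is nonlinear, its noise coefficient is not Lipschitz, and
the logarithms of the eigenvalues of $Z$ form a system of interacting interfaces.

Krajenbrink and Le Doussal \cite{KL} proposed \eqref{eq:mshe} (for real symmetric
matrices, with the Hermitian case as a variant) as a continuum limit of the matrix
polymers of \cite{OC,ABO}; see also \cite{BO}. Using path integrals, they found its
invariant measure and its weak-noise large deviations, and they suggested that it
might be integrable beyond that regime. For $d\ge2$ we know of no earlier rigorous
construction of the solution, and of no formula for its law.

\medskip

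We study \eqref{eq:mshe} in three settings, labelled by $\beta=1,2,4$. Set
\[
 \sigma=1,\,0,\,-1\quad\text{for }\beta=1,\,2,\,4,\qquad m=1+|\sigma|.
\]
For $\beta=2$ the equation is posed on $\R$. For $\beta=1$ let $J=I$. For $\beta=4$
let $d$ be even, and let $J$ be block diagonal with blocks
$\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. For a matrix $B$ and a
row $v\in\C^d$ write
\[
 B^\sharp=J^TB^TJ,\qquad v^\sharp=\bar vJ,\qquad\text{so that}\quad
 (v^\sharp)^*v^\sharp=(v^*v)^\sharp .
\]
A Hermitian matrix with $B^\sharp=B$ is real symmetric if $\beta=1$, and quaternionic
self-dual if $\beta=4$. In these two cases we pose \eqref{eq:mshe} on $x\ge0$, with
\begin{equation}\label{eq:bc}
 Z=Z^\sharp,\qquad
 \Bigl(\frac{\partial}{\partial x}+\frac\sigma2\Bigr)(Z+Z^\sharp)=0
 \qquad\text{at }x=0 .
\end{equation}
The noise is complex Hermitian in all three settings.

It is convenient to unfold the half-line. Call a matrix-valued function or measure on
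$\R$ \emph{mirror symmetric} if $f(-x)=f(x)^\sharp$; for $\beta=2$ this condition is
void. Extend $Z$ and $\dot W$ to $x<0$ by mirror symmetry. Then \eqref{eq:bc} amounts
to adding the term $\frac\sigma2\delta(x)Z$ to the right-hand side of
\eqref{eq:mshe}. Let $p^0_t(x)=(2\pi t)^{-1/2}e^{-x^2/2t}$, and let $P_t$ be the
semigroup generated by $\frac12\partial_x^2+\frac\sigma2\delta$. Its kernel $p_t$ is
symmetric, and
\begin{equation}\label{eq:kernel}
 p_t(x,y)=p^0_t(x-y)+\frac\sigma2\int_0^tp^0_{t-s}(x)\,p_s(0,y)\,ds,\qquad
 0\le p_t(x,y)\le C_T\,p^0_t(x-y)
\end{equation}
for $t\le T$. We write $|\cdot|$ for the Hilbert--Schmidt norm.

\begin{definition}\label{def:sol}
An \emph{initial datum} is a finite mirror symmetric measure $\mu$ on $\R$ with
positive semidefinite values. A \emph{solution} is a continuous, mirror symmetric,
positive semidefinite random field $Z$ on $(0,\infty)\times\R$, adapted to a
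filtration for which $W$ is a white noise as above, such that
\begin{equation}\label{eq:class}
 \sup_{0<t\le T}\Bigl(t\sup_x\E|Z(t,x)|^2+\sqrt t\int_\R\E|Z(t,x)|^2dx\Bigr)<\infty
 \quad\text{for every }T,
\end{equation}
\begin{equation}\label{eq:mild}
 Z(t,x)=P_t\mu(x)+\int_0^t\!\!\int_\R p_{t-s}(x,y)\,
 Z(s,y)^{1/2}\,W(ds,dy)\,Z(s,y)^{1/2}.
\end{equation}
The \emph{narrow wedge} is the datum $\mu=I\delta_0$.
\end{definition}

\subsection{Random matrix edge}
View the GOE, GUE and GSE as ensembles of complex Hermitian $N\times N$ matrices $M$
with density proportional to $\exp(-\tr M^2/2m)$, where $M=M^\sharp$ if $\beta\ne2$.
As $N\to\infty$, the largest distinct eigenvalues of $N^{1/6}(M-2\sqrt N)$ converge to
the points $\lambda_1>\lambda_2>\cdots$ of the Airy point process $\Ai_\beta$; see
\cite{TW1,TW2,RRV}. For $\beta=1,2$ this is the normalisation of \cite{RRV}. For
$\beta=4$ our points are $2^{2/3}$ times theirs.

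Gorin and Sodin \cite{GS} attached matrix weights to these points for $\beta=1,2$.
The weights record the coordinates of the eigenvectors. For $\beta=4$ each eigenvalue
has two eigenvectors, which leads to the following definition.

\begin{definition}\label{def:dec}
Let $\omega_1,\omega_2,\dots$ be independent rows of $d$ independent standard
Gaussian variables, real for $\beta=1$ and complex for $\beta=2,4$, and independent
of $\Ai_\beta$. Set $R_n=\omega_n^*\omega_n$ for $\beta=1,2$, and
$R_n=\omega_n^*\omega_n+(\omega_n^*\omega_n)^\sharp$ for $\beta=4$. The matrix-valued
measure $\sum_nR_n\delta_{\lambda_n}$ is the \emph{decorated Airy process}.
\end{definition}

\subsection{Main results}
Our main result identifies the Laplace transform of this measure, as a matrix, with
the solution of \eqref{eq:mshe}.

\begin{theorem}\label{thm:main}
Let $\beta\in\{1,2,4\}$ and $d\ge1$, with $d$ even if $\beta=4$. The narrow wedge
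solution exists and is unique in law. For every $\alpha>0$,
\begin{equation}\label{eq:main}
 e^{\alpha^3/12}\,Z(2\alpha^3,0)\stackrel d=\sum_{n=1}^\infty e^{\alpha\lambda_n}R_n,
 \qquad\{\lambda_n\}\sim\Ai_\beta .
\end{equation}
\end{theorem}

The case $d=1$, $\beta=1,2$ is \cite[Theorem 1.3]{GS}. (The half-line solution there
is $2Z$, since its initial mass lies entirely in $x\ge0$.) It was deduced from the
Laplace transform formulas of \cite{ACQ,CDR,Do,SS}, in the form given in \cite{BG1},
and from those of \cite{BBCW,Pa}. We use none of these formulas, and they follow from
\eqref{eq:main}. To our knowledge, all the cases with $d\ge2$ are new, and no
finite-time identity of this kind was known for $\Ai_4$.

\begin{corollary}\label{cor:law}
Let $Z$ be the narrow wedge solution. Let $z_1(t)\ge z_2(t)\ge\cdots$ be the
eigenvalues of $Z(t,0)$, where for $\beta=4$ each degenerate pair is listed once.

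\smallskip\noindent
{\rm(a)} Let $U\ge0$, with $U=U^\sharp$ if $\beta\neq2$. With $a=\frac12$ for
$\beta=1$ and $a=1$ for $\beta=2,4$,
\[
 \E\exp\Bigl(-e^{\alpha^3/12}\tr\bigl(UZ(2\alpha^3,0)\bigr)\Bigr)
 =\E\prod_{n=1}^\infty\det\bigl(I+m\,e^{\alpha\lambda_n}U\bigr)^{-a}.
\]
For $\beta=2$ this is the Fredholm determinant
$\det(1-\varphi K_{\mathrm{Airy}})_{L^2(\R)}$, where $K_{\mathrm{Airy}}$ is the Airy
kernel and $\varphi(\lambda)=1-\det(I+e^{\alpha\lambda}U)^{-1}$.

\smallskip\noindent
{\rm(b)} The matrix $Z(t,0)$ is almost surely positive definite. As $t\to\infty$, the
variables $(t/2)^{-1/3}\bigl(\log z_k(t)+t/24\bigr)$ converge in distribution to
$\lambda_k$, jointly in $k$.

\smallskip\noindent
{\rm(c)} Fix $t=2\alpha^3$. As $d\to\infty$, the variables $z_k(t)/d$ converge in
distribution to $e^{\alpha\lambda_k-\alpha^3/12}$, jointly for finitely many $k$.
\end{corollary}

By (c), the entire Airy process appears in the spectrum of the solution at a finite
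time. The smallest symplectic case is $d=2$. There $Z(t,x)$ is a $2\times2$ matrix
whose boundary value $z_1(t)I$ is scalar, and (a) reads
\[
 \E\exp\bigl(-u\,e^{\alpha^3/12}z_1(2\alpha^3)\bigr)
 =\E\prod_{n=1}^\infty\bigl(1+ue^{\alpha\lambda_n}\bigr)^{-2},\qquad
 \{\lambda_n\}\sim\Ai_4 .
\]

Remark 1.2 of \cite{GS} asks for the joint law of several entries of the right-hand
side of \eqref{eq:main}, and Theorem \ref{thm:main} identifies that law. By
\cite[Theorem 1.4]{GS}, the same matrix is the limit of the expression displayed
below. Hence we obtain the following.

\begin{corollary}
Let $\beta=1,2$, and let $M_N$ be Wigner matrices as in \cite[Theorem 1.4]{GS}: the
entries match four moments of the GOE or GUE, and have uniformly bounded moments of a
sufficiently high fixed order. Then the upper left $d\times d$ corner of
\[
 \frac N2\left[\Bigl(\frac{M_N}{2\sqrt N}\Bigr)^{2\lfloor\alpha N^{2/3}\rfloor}
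 +\Bigl(\frac{M_N}{2\sqrt N}\Bigr)^{2\lfloor\alpha N^{2/3}\rfloor+1}\right]
\]
converges in distribution to $e^{\alpha^3/12}Z(2\alpha^3,0)$.
\end{corollary}

Gorin and Sodin also ask for a direct link between random matrices and the stochastic
heat equation. We prove Theorem \ref{thm:main} by exhibiting one random matrix in
which both sides of \eqref{eq:main} can be seen. For $\zeta\in\C$ put
\[
 \cc(\zeta)=e^{|\zeta|^2/2},\qquad
 \sss(\zeta)=\frac{\zeta}{|\zeta|}\sqrt{e^{|\zeta|^2}-1},\qquad \sss(0)=0 .
\]
Given a complex $k\times l$ matrix $X$, let $g_{ij}$ act on
$(v_1,\dots,v_k,w_1,\dots,w_l)^T$ by the \emph{gate}
\begin{equation}\label{eq:gate}
 v_i'=\cc\,v_i+\sss\,w_j,\qquad w_j'=\bar\sss\,v_i+\cc\,w_j,\qquad
 \cc=\cc(X_{ij}),\quad\sss=\sss(X_{ij}),
\end{equation}
leaving the other coordinates fixed. Let $g(X)$ be the product of all the $g_{ij}$,
those with smaller $i+j$ acting first. (Gates with equal $i+j$ commute.)

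For $\nu>0$ we take centred, rotation invariant complex Gaussian entries with
\begin{equation}\label{eq:X}
 \E|X_{ij}|^2=(1+\sigma\mathbf 1_{i=j})/\nu,\qquad
 X_{ji}=\sigma X_{ij}\ \text{ if }\beta\ne2,
\end{equation}
independent apart from this symmetry. For an $N\times N$ matrix $X$, the eigenvalues
of $XX^*$ form a Laguerre ensemble with Dyson index $\beta$.

\begin{proposition}\label{prop:lag}
Let $X$ be an $N\times N$ matrix as in \eqref{eq:X}, with $N$ even if $\beta=4$. The
singular values of $g(X)$ have the form $e^{\pm r_1},\dots,e^{\pm r_N}$, and the
numbers $\log\cosh^2r_k$ have the same joint law as the eigenvalues of $XX^*$.
\end{proposition}

This produces the Airy process. On the other hand, $g(X)$ is built from local
operations on a planar lattice, and this produces the equation.

\begin{theorem}\label{thm:wp}
For every initial datum there is a solution on some probability space, and all
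solutions have the same law.
\end{theorem}

\begin{theorem}\label{thm:conv}
Let $(X_{ij})_{i,j\ge1}$ be as in \eqref{eq:X}, and let $g_{k,l}$ be the matrix $g$
built from its $k\times l$ corner. Independently of $X$, let $v_1,v_2,\dots$ be
independent standard complex Gaussian rows in $\C^d$. Let $w_1,w_2,\dots$ be further
independent copies if $\beta=2$, and $w_j=v_j^\sharp$ otherwise. Let $\Psi_{k,l}$ be
the matrix with rows $v_1,\dots,v_k,w_1,\dots,w_l$. If
\[
 \nu\to\infty,\qquad 16(k+l)/\nu^3\to t>0,\qquad 4(l-k)/\nu^2\to x,
\]
then, with $Z$ the narrow wedge solution,
\begin{equation}\label{eq:conv}
 \frac14\Bigl(\frac{\nu-1}{\nu+1}\Bigr)^{k+l}\,
 \Psi_{k,l}^*\,g_{k,l}^*\,g_{k,l}\,\Psi_{k,l}\longrightarrow Z(t,x)
\end{equation}
in distribution, jointly for any finite number of points $(t,x)$. Each moment of the
left-hand side stays bounded as $\nu\to\infty$.
\end{theorem}

\begin{remark}
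The convergence \eqref{eq:conv} is joint in space and time, whereas \eqref{eq:main}
is asserted for one $\alpha$ at a time. We do not prove pathwise uniqueness for
$d\ge2$, and we do not treat the equation with real symmetric noise.
\end{remark}

Several ideas in the proofs come from earlier work. Proposition \ref{prop:lag} is a
relative of the last passage identities of Johansson \cite{Jo} and Baik and Rains
\cite{BR}, and of the link between Brownian motion on triangular groups and random
matrices used by Bougerol and Jeulin \cite{BJ}. Product formulas for invariant
measures in coordinates given by $2\times2$ gates are due to Lu \cite{Lu} and, for
noncompact groups, to Caine and Pickrell \cite{CP}. Our choice of gates was guided by
the moment formulas for the Beta polymer \cite{BC}. Uniqueness is proved by
self-duality, a method used by Mytnik \cite{My} for mutually catalytic branching. The
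scaling limit follows the martingale approach of Bertini and Giacomin \cite{BeG}. The
discrete equation to which we apply it is a stochastic telegraph equation, similar to
the one obtained from the six-vertex model in \cite{BG2,ST}.

\section{Proofs}

We first deduce Theorem \ref{thm:main} and Corollary \ref{cor:law} from Proposition
\ref{prop:lag} and Theorems \ref{thm:wp} and \ref{thm:conv}. These three results are
then proved in Sections \ref{s:lag}--\ref{s:limit}.

\subsection{The exact law}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Existence and uniqueness are part of Theorem \ref{thm:wp}. Take
$N=\alpha^3\nu^3/16+O(1)$ even, and write $g=g_{N,N}$, $\Psi=\Psi_{N,N}$. By Theorem
\ref{thm:conv} and the expansion
$2N\log\frac{\nu+1}{\nu-1}=\frac{4N}\nu+\frac{\alpha^3}{12}+o(1)$,
\begin{equation}\label{eq:left}
 \tfrac14e^{-4N/\nu}\,\Psi^*g^*g\Psi\longrightarrow e^{\alpha^3/12}Z(2\alpha^3,0)
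\end{equation}
in distribution, with bounded expectations. We compute the same limit from the
spectrum of $g^*g$.

For $\beta=1,4$ consider the antiunitary map $\Theta(v,w)=(\bar w,\sigma\bar v)$ of
$\C^{2N}$. From \eqref{eq:gate} and \eqref{eq:X} we have
$\Theta g_{ij}=g_{ji}\Theta$. Therefore
\begin{equation}\label{eq:theta}
 \Theta g=g\Theta,\qquad\Theta^2=\sigma,\qquad\Theta\Psi=\Psi J .
\end{equation}
Condition on $X$ and expand $\Psi$ in an orthonormal eigenbasis of $g^*g$.

For $\beta=2$ the rows of coefficients are independent standard complex Gaussians.
For $\beta=1$ choose the basis in the real space fixed by $\Theta$. The columns of
$\Psi$ are independent standard Gaussian vectors of that space, so the rows are
independent standard real Gaussians. For $\beta=4$ choose a basis made of pairs
$(e,\Theta e)$. The odd columns of $\Psi$ are independent standard Gaussian vectors of
$\C^{2N}$, and they determine the even columns by \eqref{eq:theta}. Each pair thus
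gives two rows $\omega,\pm\omega^\sharp$, with independent standard complex $\omega$.

Let $r_1\ge r_2\ge\dots\ge0$ be as in Proposition \ref{prop:lag}, with degenerate
pairs listed once for $\beta=4$. In all three cases we have shown that
\[
 \Psi^*g^*g\Psi\stackrel d=\sum_k\bigl(e^{2r_k}R_k+e^{-2r_k}R_k'\bigr),
\]
where $R_k,R_k'$ are independent copies of $R_1$, independent of $(r_k)$. Put
$x_k=\log\cosh^2r_k-4N/\nu$. Since $e^{2r}=4\cosh^2r+O(1)$ and $Ne^{-4N/\nu}\to0$,
the left-hand side of \eqref{eq:left} may be replaced by $\sum_ke^{x_k}R_k$, with an
error tending to zero in $L^1$. In particular $\E\sum_ke^{x_k}$ is bounded.

The distinct eigenvalues $\ell_k$ of $XX^*$ have density proportional to
\[
 \prod_{j<k}|\ell_j-\ell_k|^\beta\,\exp(-\nu\tr XX^*/m).
\]
The soft edge limit of the Laguerre ensembles \cite[Theorem 1.4]{RRV} states, in our
normalisation, that $(\nu\ell_k-4N)/(2^{4/3}N^{1/3})\to\lambda_k$ in distribution,
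jointly for finitely many $k$. Since $2^{4/3}N^{1/3}/\nu\to\alpha$, Proposition
\ref{prop:lag} gives $x_k\to\alpha\lambda_k$ in the same sense.

It remains to control the tail of the sum. Keep $N$ and replace $\nu$ by $2\nu$. This
replaces $\alpha$ by $\alpha/2$ and, by Proposition \ref{prop:lag}, the law of
$(x_k)$ by that of $(x_k/2)$. Hence $\E\sum_ke^{x_k/2}$ is bounded as well. Now
\[
 \sum_{k>K}e^{x_k}\le e^{x_K/2}\sum_ke^{x_k/2},
\]
and $\lambda_K\to-\infty$. So $\sum_{k>K}e^{x_k}R_k$ tends to zero in probability
when first $\nu\to\infty$ and then $K\to\infty$. The series in \eqref{eq:main}
converges by Fatou's lemma, and it is the limit in distribution of
$\sum_ke^{x_k}R_k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:law}]
For (a), integrate out the Gaussian rows in \eqref{eq:main}. For $\beta=2$, use also
that $\Ai_2$ is determinantal with kernel $K_{\mathrm{Airy}}$.

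For (b), let $y_k$ be the $k$-th eigenvalue of $\sum_ne^{\alpha\lambda_n}R_n$, and
let $c_k$ be that of $R_1+\dots+R_k$, with the same convention for $\beta=4$. Almost
surely $c_k>0$. The min-max principle gives
\[
 c_k\,e^{\alpha\lambda_k}\le y_k\le
 e^{\alpha\lambda_k}\sum_{n\ge k}e^{\alpha(\lambda_n-\lambda_k)}\tr R_n .
\]
The last sum is finite and decreases in $\alpha$. Thus $y_k>0$, and
$\log y_k=\alpha\lambda_k+O(1)$ almost surely as $\alpha\to\infty$.

For (c), the nonzero eigenvalues of $d^{-1}\sum_ne^{\alpha\lambda_n}R_n$ are those of
the Gram matrix of the rows $d^{-1/2}e^{\alpha\lambda_n/2}\omega_n$ (together with
their images under $\sharp$ if $\beta=4$). Given $(\lambda_n)$, the mean square
Hilbert--Schmidt distance from this Gram matrix to the diagonal matrix with entries
$e^{\alpha\lambda_n}$ is at most $Cd^{-1}(\sum_ne^{\alpha\lambda_n})^2$.
\end{proof}

\subsection{Singular values}\label{s:lag}

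\begin{proof}[Proof of Proposition \ref{prop:lag}]
Each gate preserves the form $|v|^2-|w|^2$, so
\[
 g=\begin{pmatrix}A&B\\B'&A'\end{pmatrix}\in U(N,N).
\]
By the Cartan decomposition of $U(N,N)$, the singular values of $g$ are
$e^{\pm r_k}$, where $\cosh r_k$ are those of $A$. Put $S=A^{-1}B$. The defining
relations of $U(N,N)$ give
\[
 S^*=A'^{-1}B',\qquad I-SS^*=A^{-1}(A^{-1})^*,\qquad I-S^*S=A'^{-1}(A'^{-1})^* .
\]
For $\beta=1,4$, the first identity in \eqref{eq:theta} gives $A'=\bar A$ and
$B'=\sigma\bar B$, so $S^T=\sigma S$. Thus $S$ lies in the same linear space
$\mathcal V$ as $X$. We compute the Jacobian of the map $X\mapsto S$.

Write $\cc_{ij}=\cc(X_{ij})$. The matrices $A,A'$ are lower triangular, with
$A_{ii}=\prod_j\cc_{ij}$ and $A'_{jj}=\prod_i\cc_{ij}$. Let $\Pi(Y)$ be the product
of the leading principal minors of $Y$ of orders $1,\dots,N-1$. Then
\begin{equation}\label{eq:minors}
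\begin{gathered}
 \mathcal D:=\det(I-SS^*)=\prod_{i,j}\cc_{ij}^{-2}=e^{-\tr XX^*},\\
 \Pi(I-SS^*)=\prod_{i,j}\cc_{ij}^{-2(N-i)},\qquad
 \Pi(I-S^*S)=\prod_{i,j}\cc_{ij}^{-2(N-j)} .
\end{gathered}
\end{equation}

If the $v$-component of $g(v,w)$ vanishes, then $v=-Sw$. Rewrite each gate as
$v_i=(v_i'-\sss w_j)/\cc$, $w_j'=(\bar\sss v_i'+w_j)/\cc$. This expresses $-S_{ij}$
as a sum over lattice paths from $(1,j)$ to $(i,1)$, each step of which increases the
first index or decreases the second. Only one such path visits $(i,j)$. Consequently
\[
 S_{ij}=\frac{\sss}{\cc}(X_{ij})\prod_{i'<i}\cc_{i'j}^{-1}\prod_{j'<j}\cc_{ij'}^{-1}
 +\bigl(\text{a function of the $X_{i'j'}$ with $i'+j'<i+j$}\bigr).
\]
The map $\sss/\cc$ is a diffeomorphism of $\C$ onto the unit disc, with Jacobian
$\cc^{-2}$. Hence $X\mapsto S$ is an injective local diffeomorphism of $\mathcal V$
into its open unit ball for the operator norm. It is proper by the first line of
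\eqref{eq:minors}, and so it is onto. Its Jacobian is the product of
\[
 f_{ij}=\cc_{ij}^{-2}\prod_{i'<i}\cc_{i'j}^{-2}\prod_{j'<j}\cc_{ij'}^{-2}
\]
over all $(i,j)$ if $\beta=2$, over $i\ge j$ if $\beta=1$, and over $i>j$ if
$\beta=4$. By \eqref{eq:minors},
\[
 \prod_{i,j}f_{ij}=\mathcal D\,\Pi(I-SS^*)\,\Pi(I-S^*S),\qquad
 \prod_if_{ii}=\mathcal D .
\]
For $\beta=1,4$ we have $f_{ij}=f_{ji}$, and the two factors $\Pi$ coincide. The
Jacobian is therefore
\begin{equation}\label{eq:jac}
 \mathcal D\,\Pi(I-SS^*),\qquad\mathcal D\,\Pi(I-SS^*)\,\Pi(I-S^*S),\qquad\Pi(I-SS^*)
\end{equation}
for $\beta=1,2,4$, respectively.

Next we average over eigenvectors. Let $\Delta$ be the Vandermonde determinant, let
$Y>0$ have distinct eigenvalues $y_1,\dots,y_N$, and let $U$ be a Haar unitary. The
eigenvalues of the leading corners of $UYU^*$ are uniformly distributed on the
Gelfand--Tsetlin polytope with top row $y$, whose volume is a constant multiple of
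$|\Delta(y)|$; see \cite{Ba}. The coordinatewise logarithm maps this polytope onto the
one with top row $\log y$, with Jacobian $1/\Pi$. Hence
\begin{equation}\label{eq:GT}
 \E\,\frac1{\Pi(UYU^*)}=\frac{\Delta(\log y)}{\Delta(y)} .
\end{equation}
If instead $Y$ has $N/2$ distinct eigenvalues $y_k$, each of multiplicity two, then by
continuity the right-hand side becomes $(\Delta(\log y)/\Delta(y))^4\prod_ky_k^{-1}$.

We now use polar coordinates in $\mathcal V$ \cite{Hua}. These are $S=U\Sigma V$ for
$\beta=2$ and $S=U\Sigma U^T$ for $\beta=1,4$, with $\Sigma$ in normal form. Lebesgue
measure is a constant times the product of Haar measures and $|\Delta(y)|^\beta dy$,
where $y$ lists the distinct eigenvalues of $I-SS^*$. Divide by \eqref{eq:jac} and
apply \eqref{eq:GT}, twice if $\beta=2$. In each case Lebesgue measure $dX$ is
carried to a constant multiple of
\[
 |\Delta(\log y)|^\beta\prod_k\frac{dy_k}{y_k}=|\Delta(\ell)|^\beta\,d\ell,\qquad
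 \ell_k=-\log y_k=\log\cosh^2r_k .
\]
The same polar coordinates give this measure for the distinct eigenvalues of $XX^*$.
Finally, the density of $X$ is proportional to $\exp(-\nu\tr XX^*/m)$, and by
\eqref{eq:minors} the trace $\tr XX^*$ equals the sum of the $\ell_k$ with
multiplicities.
\end{proof}

\subsection{Self-duality}
Write $Z_t=Z(t,\cdot)$, $Z_0=\mu$ and $\la Z,Y\ra=\int_\R\tr(ZY)$. One of the two
arguments may be a measure.

\begin{lemma}\label{lem:dual}
Let $Z$ and $Y$ be independent solutions with data $\mu$ and $\mu'$. Let $0\le a<b$,
and let $H$ be bounded and measurable with respect to the filtration of $Z$ at time
$a$. Then
\[
 \E\bigl[He^{-\la Z_b,\mu'\ra}\bigr]=\E\bigl[He^{-\la Z_a,Y_{b-a}\ra}\bigr].
\]
\end{lemma}

\begin{proof}
Let $Q(Z,Y)=\int\tr(ZYZY)\,dx$ and $F(Z,Y)=\frac m2e^{-\la Z,Y\ra}Q(Z,Y)$. The proof
rests on the symmetry $F(Z,Y)=F(Y,Z)$.

Let $\phi$ be an initial datum and $c>0$. By \eqref{eq:mild} and the stochastic
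Fubini theorem, $s\mapsto\la Z_s,P_{c-s}\phi\ra$ is a nonnegative martingale on
$[0,c]$, with bracket $m\int Q(Z_s,P_{c-s}\phi)\,ds$. The factor $m$ comes from the
mirror symmetry of the noise. The same holds for $Y$. Moreover, $Z_s$ and $Y_s$ are
almost surely initial data, since their expected masses are finite.

Take an equally spaced partition $a=s_0<\dots<s_n=b$. For $s\in(s_k,s_{k+1})$ set
$\bar Z_s=P_{s-s_k}Z_{s_k}$ and $\bar Y_{b-s}=P_{s_{k+1}-s}Y_{b-s_{k+1}}$. Put
\[
 E_k=\E\bigl[He^{-\la Z_{s_k},Y_{b-s_k}\ra}\bigr],\qquad
 E_k'=\E\bigl[He^{-\la Z_{s_k},P_{s_{k+1}-s_k}Y_{b-s_{k+1}}\ra}\bigr].
\]
Apply It\^o's formula conditionally on $Y$ to compute $E_{k+1}-E_k'$, and
conditionally on $Z$ to compute $E_k-E_k'$. Subtracting and summing over $k$, we get
\begin{equation}\label{eq:tele}
 E_n-E_0=\int_a^b\E\Bigl[H\bigl(F(Z_s,\bar Y_{b-s})-F(\bar Z_s,Y_{b-s})\bigr)\Bigr]ds .
\end{equation}
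The fields $\bar Z_s$ and $\bar Y_{b-s}$ are conditional expectations of $Z_s$ and
$Y_{b-s}$, so they obey the bounds \eqref{eq:class}. By independence, the integrand
is at most
\[
 C\min\bigl\{s^{-1}(b-s)^{-1/2},\ s^{-1/2}(b-s)^{-1}\bigr\},
\]
which is integrable. For fixed $s\in(a,b)$, \eqref{eq:kernel}--\eqref{eq:mild} give
\[
 \int\E|Z_s-\bar Z_s|^2dx\le C\int_{s_k}^s(s-r)^{-1/2}r^{-1/2}\,dr\longrightarrow0
 \qquad(n\to\infty).
\]
Hence $\la\bar Z_s,Y_{b-s}\ra\to\la Z_s,Y_{b-s}\ra$ in $L^1$. Also, by independence,
\[
 \E\bigl|Q(\bar Z_s,Y_{b-s})-Q(Z_s,Y_{b-s})\bigr|\le\sup_x\E|Y_{b-s}|^2
 \int\E\,|\bar Z_s-Z_s|\bigl(|\bar Z_s|+|Z_s|\bigr)dx\longrightarrow0 .
\]
The same holds with $Z$ and $Y$ exchanged. So both terms in \eqref{eq:tele} converge
in $L^1$ to $F(Z_s,Y_{b-s})$, and the integral tends to zero. The left-hand side does
not depend on $n$, so it vanishes.
\end{proof}

\subsection{A discrete equation and its moments}
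Set
\[
 \eps=\frac1{\nu+1},\qquad\gamma=\frac{\nu+1}{\nu-1}=\frac1{1-2\eps},\qquad
 h=4\eps^2,\qquad\tau=16\eps^3(1-\eps).
\]
Fix a datum $\mu\ne0$, a time horizon $T$, and $q\ge2$. We write $\|\cdot\|$ for the
$L^q$ norm. Constants $C$ may depend on $\mu,T,q,d$, and $\eps$ is assumed small in
terms of these.

Extend the array \eqref{eq:X} to $\mathbb Z^2$, and place the vertex $(i,j)$ at the
point $z=(t_z,x_z)=(\tau(i+j),h(j-i))$. Two lines pass through it. The line of $v_i$
moves to the right as time increases, and the line of $w_j$ moves to the left. An
edge $e$ is assigned the location $(t_e,x_e)$ of the vertex that it enters. It
carries a row $\psi_e\in\C^d$, and the rows leaving a vertex are obtained from those
entering it by \eqref{eq:gate}. Define
\[
 u_e=h^{-1}\gamma^{-t_e/\tau}\,\psi_e^*\psi_e .
\]
The rows are prescribed, independently of $X$, on a set $\In$ of input edges. They
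vanish on edges that cannot be reached from $\In$. We use two inputs.

\smallskip\noindent
(W) \emph{The wedge}, for $\mu=I\delta_0$. For $i,j\ge1$, the right-moving edge
entering $(i,1)$ carries $\sqrt\eps\,v_i$, and the left-moving edge entering $(1,j)$
carries $\sqrt\eps\,w_j$. Here $v_i,w_j$ are as in Theorem \ref{thm:conv}.

\smallskip\noindent
(S) \emph{The slice}, for any $\mu$. Let $n_0=\lceil1/\eps\rceil$. For $t_z=0$ put
$\mu_z=\mu([x_z,x_z+2hn_0))/(2n_0)$. The right-moving edge entering $z$ carries
$\omega_z\mu_z^{1/2}$, with independent standard complex Gaussian rows $\omega_z$. For
$\beta=2$ the left-moving edges carry an independent copy of these rows. For
$\beta=1,4$ they carry the $\sharp$-images of the rows on the mirror edges.

\smallskip
For $\beta=1,4$ the mirror symmetry of the input propagates, by \eqref{eq:theta}. In
both cases the inputs are independent up to this symmetry, and they satisfy
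$h\|u_e\|\le C\eps$ and $\sum_{\In}h\|u_e\|\le C$. Computing the mean and the variance
gives
\begin{equation}\label{eq:input}
 \sum_{e\in\In}h\,\varphi(t_e,x_e)\,u_e\longrightarrow\int\varphi(0,x)\,\mu(dx)
 \quad\text{in $L^2$, for bounded continuous }\varphi .
\end{equation}

Let $u_z^+$ and $u_z^-$ be the values of $u$ on the right- and left-moving edges
entering $z$. The gate adds the same matrix
\[
 |\sss|^2(v^*v+w^*w)+\cc\,(\sss\,v^*w+\bar\sss\,w^*v)
\]
to $v^*v$ and to $w^*w$. Off the axis $x=0$ we have $\E|\sss|^2=\gamma\eps$. Hence
the edge $e\notin\In$ that leaves $z$ in the direction $\pm$ satisfies
\begin{equation}\label{eq:rec}
 u_e=(1-\eps)u_z^\pm+\eps u_z^\mp+\eta_z+\xi_z ,
\end{equation}
where
\begin{gather*}
 \eta_z=\theta\,\mathbf 1_{x_z=0}\,(u_z^++u_z^-),\qquad
 \theta=\gamma^{-1}\E|\sss(X_{00})|^2-\eps=\sigma\eps+O(\eps^2),\\
 \gamma\,\xi_z=\bigl(|\sss|^2-\E|\sss|^2\bigr)(u_z^++u_z^-)
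 +h^{-1}\gamma^{-t_z/\tau}\,\cc\,(\sss\,v^*w+\bar\sss\,w^*v).
\end{gather*}
The phase of $\sss$ is uniform and independent of $|\sss|$, so $\xi_z$ is centred
given the past. Any fixed $L^r$ norm of $\sss$ is $O(\sqrt\eps)$. With
$U_z=\|u_z^+\|+\|u_z^-\|$, this gives $\|\xi_z\|\le C\sqrt\eps\,U_z$. Reveal the gates
in order of time, one gate or one mirror pair at a time. The inequalities of
Burkholder and Minkowski give, for deterministic coefficients $\varphi_z$,
\begin{equation}\label{eq:bdg}
 \Bigl\|\sum_z\varphi_z\xi_z\Bigr\|^2\le C\eps\sum_z\varphi_z^2\,U_z^2 .
\end{equation}

The first two terms of \eqref{eq:rec} describe a walk on edges which reverses its
direction with probability $\eps$ at each step. Let $K(e',e)$ be the probability that
the walk started at $e'$ visits $e$. Let $G(z,e)$ be the sum of $K(e',e)$ over the two
edges $e'$ leaving $z$. Iterating \eqref{eq:rec} gives
\begin{equation}\label{eq:duhamel}
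 u_e=\sum_{e'\in\In}K(e',e)\,u_{e'}+\sum_zG(z,e)\,(\eta_z+\xi_z).
\end{equation}
Write $K=K^0+K^1$ and $G=G^0+G^1$, where the superscript $0$ denotes the contribution
of paths that never turn. Thus $G^0(z,e)=(1-\eps)^{n-1}$ if $z$ lies on the line of
$e$ and $t_e-t_z=n\tau>0$, and $G^0(z,e)=0$ otherwise. The walk is doubly stochastic,
so the sum of $G(z,e)$ over the vertices of one time level is at most $1$. For points
of the plane put
\[
 D\bigl((t,x),(t',x')\bigr)=\eps^2+|t-t'|+(x-x')^2 .
\]

\begin{lemma}\label{lem:llt}
We have $K^1(e',e)\le Ch\,D(e',e)^{-1/2}$. As $\eps\to0$,
\[
 h^{-1}K^1(e',e)-p^0_{t_e-t_{e'}}(x_e-x_{e'})\longrightarrow0,
\]
uniformly as long as $t_e-t_{e'}$ stays in a compact subset of $(0,\infty)$. The same
statements hold for $G^1/2$.
\end{lemma}

\begin{proof}
Suppose that a path from $e'$ to $e$ has $a\ge1$ right-moving and $b\ge1$ left-moving
edges, both end edges included. Counting the ways to split $a$ and $b$ into runs
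gives
\[
 K^1(e',e)=\eps\,\mathbb P(B_{a-1}-B'_{b-1}=\iota).
\]
Here $B_{a-1},B'_{b-1}$ are independent binomial variables with success probability
$\eps$. The number $\iota$ is $1$ if both end edges move right, $-1$ if both move
left, and $0$ otherwise. The difference has variance $V=(a+b-2)\eps(1-\eps)$ and mean
$\eps(a-b)=O(1+V)$.

The local limit theorem for sums of independent Bernoulli variables (see \cite{Pi})
states that the probability equals $p^0_V(\iota-\eps(a-b))+O(1/V)$, with an absolute
constant. Using the trivial bound when $V\le1$, we see that it is at most
$C(1+V+\eps^2(a-b)^2)^{-1/2}$. Both claims follow, since
$16\eps^2V=t_e-t_{e'}-\tau$ and $4\eps^2(a-b)=x_e-x_{e'}\pm h$. If there is no such
path, then $K^1=0$ and $|x_e-x_{e'}|\ge(t_e-t_{e'})h/\tau$, so the Gaussian term
tends to zero as well.
\end{proof}

We measure the size of $u$ by the weight
\[
 \Phi(z)=\Bigl(\int\frac{\tr\mu(dy)}{D((0,y),z)}\Bigr)^{1/2}.
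\]
We have $D(z,z'')\le2D(z,z')+2D(z',z'')$, and this has two consequences. First, if
$z$ and $z'$ are at most $n$ lattice steps apart, then
$D(z,z')\le C\eps^2(1+\eps n)^2$, and so
\begin{equation}\label{eq:slow}
 D(\cdot,z)\le C(1+\eps n)^2D(\cdot,z'),\qquad\Phi(z')\le C(1+\eps n)\,\Phi(z).
\end{equation}
Second,
\[
 \frac1{D(z,z')D(z',z'')}\le\frac2{D(z,z'')}
 \Bigl(\frac1{D(z,z')}+\frac1{D(z',z'')}\Bigr).
\]
Also $\int_0^te^{-\kappa(t-s)}(s^{-1/2}+(t-s)^{-1/2})\,ds\le C\kappa^{-1/2}$. Together
these show that $\Phi_\kappa(t,x)=e^{\kappa t}\Phi(t,x)$ satisfies, for $z=(t,x)$ and
$\kappa\ge1$,
\begin{equation}\label{eq:3G}
\begin{aligned}
 \int_0^t\!\!\int_\R\frac{\Phi_\kappa(s,y)^2}{D((s,y),z)}\,dy\,ds
 &\le C\kappa^{-1/2}\,\Phi_\kappa(z)^2,\\
 \int_0^t\frac{\Phi_\kappa(s,0)}{D((s,0),z)^{1/2}}\,ds
 &\le C\kappa^{-1/2}\,\Phi_\kappa(z).
\end{aligned}
\end{equation}
Attach to a vertex $z$ the cell $[t_z,t_z+\tau)\times[x_z-h,x_z+h)$, of area
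$2h\tau=8\eps h^2(1-\eps)$. By \eqref{eq:slow}, the bounds \eqref{eq:3G} also hold for
Riemann sums over these cells, provided that $\kappa\tau\le1$.

Both inputs satisfy
\begin{equation}\label{eq:inbound}
 \|u_{e'}\|\le C\Phi(e')\quad(e'\in\In),\qquad
 \sum_{e'\in\In}K(e',e)\,\|u_{e'}\|\le C\Phi(e).
\end{equation}
Indeed, for (W) the $i$-th input has $h\|u_{e'}\|\le C\eps e^{-2\eps i}$, and it lies
$i+1$ steps from the origin. For (S), $h\|u_{e'}\|$ is at most $C\eps$ times the
$\tr\mu$-mass of a window on which $D((0,y),e')\le C\eps^2$, and each $y$ lies in
$O(1/\eps)$ windows. Now \eqref{eq:inbound} follows from Lemma \ref{lem:llt},
\eqref{eq:slow}, and the Cauchy--Schwarz bound
$\int D((0,y),e)^{-1/2}\tr\mu(dy)\le C\Phi(e)$.

\begin{lemma}\label{lem:mom}
For small $\eps$ and all $t_e\le T$ we have $\|u_e\|\le C\Phi(e)$.
\end{lemma}

\begin{proof}
Let $\MM=\sup_{t_e\le T}\|u_e\|/\Phi_\kappa(e)$. This is finite by \eqref{eq:rec},
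\eqref{eq:slow} and \eqref{eq:inbound}, since there are finitely many time steps. In
this proof the constants do not depend on $\kappa$. Split
\[
 u_e=\bar u_e+\hat u_e,\qquad\hat u_e=\sum_zG^0(z,e)\,\xi_z .
\]
We estimate the terms of \eqref{eq:duhamel} that make up $\bar u_e$. The input is
covered by \eqref{eq:inbound}. A line meets the axis once, so the term with $G^0\eta$
has norm at most $C\eps\MM\Phi_\kappa(e)$. For the terms with $G^1\eta$ and $G^1\xi$
use Lemma \ref{lem:llt}, \eqref{eq:bdg} and \eqref{eq:3G}; note that $\eps h$ is
comparable to $\tau$. The result is
\begin{equation}\label{eq:bar}
 \|\bar u_e\|\le C\bigl(1+(\kappa^{-1/4}+\eps)\MM\bigr)\Phi_\kappa(e).
\end{equation}

The term $\hat u_e$ is not small, but it becomes small after averaging. Let $\pi_e$ be
weights on edges that lie on distinct parallel lines. Each vertex lies on at most one
of these lines. So \eqref{eq:bdg} and \eqref{eq:slow} give
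\begin{equation}\label{eq:hat}
 \Bigl\|\sum_e\pi_e\hat u_e\Bigr\|^2\le C\MM^2\sum_e\pi_e^2\,\Phi_\kappa(e)^2 .
\end{equation}

To close the estimate we bound a single $u_e$ by such an average, using the linear
equation for the rows. Put $\chi_e=h^{-1/2}\gamma^{-t_e/2\tau}\psi_e$, so that
$|\chi_e|^2=\tr u_e$. We may assume that $e$ comes after the input edge $e'$ of its
line. Let $z_1,z_2,\dots$ be the vertices between them, counted backwards from $e$,
and let $e_n$ be the edge of the other line entering $z_n$. At $z_n$ the row $\chi$
on our line is replaced by
\[
 \gamma^{-1/2}(\E\cc)\,\chi+\zeta_n,\qquad
 \zeta_n=\gamma^{-1/2}\bigl((\cc-\E\cc)\chi+\sss\chi_{e_n}\bigr),
\]
with $\bar\sss$ in place of $\sss$ on a left-moving line. Off the axis,
$\gamma^{-1}(\E\cc)^2\le\gamma^{-1}\E\cc^2=1-\eps$. At the single vertex on the axis
this quantity is bounded. Hence $\chi_e=a'\chi_{e'}+\sum_na_n\zeta_n$, with
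deterministic coefficients satisfying $a_n^2\le Ce^{-\eps n}$ and
$a'^2\le Ce^{-\eps(t_e-t_{e'})/\tau}$.

Taken in order of time, the $\zeta_n$ are martingale differences. Their conditional
variances are at most $C(\eps^2|\chi|^2+\eps|\chi_{e_n}|^2)$, and
$\bigl\||\zeta_n|^2\bigr\|\le C\eps U_{z_n}$. The Burkholder--Rosenthal inequality
\cite{Bu} in $L^{2q}$ states that
\[
 \Bigl\|\,\Bigl|\sum_na_n\zeta_n\Bigr|^2\Bigr\|\le
 C\Bigl\|\sum_na_n^2\,\E\bigl[|\zeta_n|^2\bigm|\text{past}\bigr]\Bigr\|
 +C\Bigl(\sum_na_n^{2q}\,\bigl\||\zeta_n|^2\bigr\|^q\Bigr)^{1/q}.
\]
With \eqref{eq:slow} and \eqref{eq:inbound}, this yields
\[
 \|u_e\|\le C\Phi(e)+C\Bigl\|\sum_n\eps e^{-\eps n}u_{e_n}\Bigr\|
 +C\eps^{1-1/q}\MM\,\Phi_\kappa(e).
\]
The edges $e_n$ lie on distinct parallel lines. We may therefore apply \eqref{eq:bar}
and \eqref{eq:hat} to the middle term, and we obtain
\[
 \MM\le C+C(\kappa^{-1/4}+\eps^{1/2})\MM .
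\]
Choose $\kappa$ large and then $\eps$ small.
\end{proof}

\subsection{The scaling limit}\label{s:limit}
Let $\Phi^0$ be the weight $\Phi$ with $\eps=0$. The bounds \eqref{eq:3G} hold at
$\eps=0$ too, and
\begin{equation}\label{eq:phi0}
 \Phi\le\Phi^0,\qquad\Phi^0(t,x)^2\le C/t,\qquad\int\Phi^0(t,x)^2dx\le Ct^{-1/2}.
\end{equation}
Define $\Xi(s,y)=\xi_z/\tau$ on the cell of $z$. For vertices on the axis define
$b(s)=h\eta_z/\tau$ on $[t_z,t_z+2\tau)$. By Lemma \ref{lem:mom}, \eqref{eq:bdg} and
Jensen's inequality on each cell, for deterministic $\varphi$ and times up to $T$,
\begin{equation}\label{eq:iso}
 \|b(s)\|\le C\Phi^0(s,0),\qquad
 \Bigl\|\iint\varphi\,\Xi\Bigr\|^2\le C\iint\varphi^2\,(\Phi^0)^2 .
\end{equation}
We compare $u$ with the continuous, mirror symmetric field
\begin{equation}\label{eq:Zeps}
 Z^\eps(t,x)=p^0_t*\mu(x)+\int_0^tp^0_{t-s}(x)\,b(s)\,ds
 +\int_0^t\!\!\int_\R p^0_{t-s}(x-y)\,\Xi(s,y)\,dy\,ds .
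\end{equation}
Since $p^0_t(x)\le C(t+x^2)^{-1/2}$, the bounds \eqref{eq:3G} and \eqref{eq:iso} give
\begin{equation}\label{eq:Zbound}
 \|Z^\eps(t,x)\|\le C\Phi^0(t,x).
\end{equation}
On a compact subset of $[t_0,T]\times\R$, with $t_0>0$, we also have
\[
 \|Z^\eps(t,x)-Z^\eps(t',x')\|\le C\bigl(|t-t'|^{1/4}+|x-x'|^{1/2}\bigr).
\]
Indeed, for $s\le t_0/2$ the kernels in \eqref{eq:Zeps} are uniformly Lipschitz in
$(t,x)$, while $(\Phi^0)^2$ and $\Phi^0(\cdot,0)$ are integrable. For $s\ge t_0/2$ the
weight $\Phi^0$ is bounded, and the usual estimates for increments of the heat kernel
apply \cite{Wa}. Since $q$ is arbitrary, Kolmogorov's criterion shows that $Z^\eps$ is
tight for locally uniform convergence on $(0,\infty)\times\R$.

\begin{lemma}\label{lem:avg}
Fix $(t,x)$ with $0<t<T$. For each $\eps$, let $\pi$ be a probability vector on edges
that lie on distinct parallel lines. Suppose that $\max_e\pi_e\to0$, and that the
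locations of these edges tend to $(t,x)$ uniformly. Then
$\bigl\|\sum_e\pi_eu_e-Z^\eps(t,x)\bigr\|\to0$.
\end{lemma}

\begin{proof}
All moments are bounded, so we may take $q=2$. Average \eqref{eq:duhamel} with the
weights $\pi_e$. The term with $G^0\xi$ is $O(\max_e\pi_e^{1/2})$ by \eqref{eq:hat},
and the term with $G^0\eta$ is $O(\eps)$. The input term with $K^0$ is
$O(\eps^{-1}e^{-\eps t/2\tau})$, and so is the contribution of inputs at times after
$t/2$. The rest of the input term converges to $p^0_t*\mu(x)$, by Lemma \ref{lem:llt}
and \eqref{eq:input}.

The two remaining terms have the form of the two integrals in \eqref{eq:Zeps}, with
the heat kernel replaced by the step function $\sum_e\pi_eG^1(z,e)/2h$. Fix
$0<r<t/2$. For $s\le t-r$ the difference of the kernels tends to zero uniformly, by
Lemma \ref{lem:llt}. Its contribution vanishes by \eqref{eq:phi0} and \eqref{eq:iso}.
For $s>t-r$ the weight $\Phi^0$ is bounded. Each kernel $G^1(\cdot,e)/2h$ is at most
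$C(\eps^2+|t_e-s|)^{-1/2}$ and has spatial integral at most $1$. So these times
contribute $O(r^{1/4})+o(1)$, and the same is true in \eqref{eq:Zeps}. Let $r\to0$.
\end{proof}

\begin{lemma}\label{lem:limit}
For either input, every limit in distribution of $Z^\eps$ along a sequence
$\eps\to0$ is a solution with datum $\mu$.
\end{lemma}

\begin{proof}
A limit $Z$ is continuous and mirror symmetric. It is positive semidefinite by Lemma
\ref{lem:avg}. It satisfies \eqref{eq:class} by \eqref{eq:phi0}, \eqref{eq:Zbound}
and Fatou's lemma.

Let $f$ be a smooth, compactly supported, mirror symmetric function with Hermitian
values. By \eqref{eq:Zeps},
\begin{align*}
 M^\eps_t(f)&:=\la Z^\eps_t,f\ra-\la\mu,f\ra-\frac12\int_0^t\la Z^\eps_s,f''\ra\,ds
 -\int_0^t\tr\bigl(f(0)b(s)\bigr)\,ds\\
 &\phantom{:}=\int_0^t\la\Xi(s,\cdot),f\ra\,ds .
\end{align*}
For $t\in\tau\mathbb Z$ this is the martingale $\sum_{t_z<t}2h\tr(f_z\xi_z)$, where
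$f_z$ is the average of $f$ over the cell of $z$. We identify the boundary term and
the bracket by averaging over blocks of side $L=\lfloor\eps^{-1/2}\rfloor$. By
\eqref{eq:slow}, $\Phi$ varies by a bounded factor within such a block.

On the axis, $b=(\sigma/4+O(\eps))(u_z^++u_z^-)$. Average over $L$ consecutive
vertices and apply Lemma \ref{lem:avg} in each direction. Dominated convergence, with
the bound $Cs^{-1/2}$, gives
\begin{equation}\label{eq:bdry}
 \Bigl\|\int_0^tb(s)\,ds-\frac\sigma2\int_0^tZ^\eps(s,0)\,ds\Bigr\|\longrightarrow0 .
\end{equation}

For the bracket, note that
\[
 \tr\bigl(f(\sss\,v^*w+\bar\sss\,w^*v)\bigr)=2\operatorname{Re}(\sss\,wfv^*),\qquad
 |wfv^*|^2=\tr(f\,v^*v\,f\,w^*w).
\]
Off the axis, $\E\cc^2|\sss|^2=\eps+O(\eps^2)$. The conditional variance of
$2h\tr(f_z\xi_z)$ is therefore
\[
 2h\tau\Bigl[\tr\bigl(f_zu_z^+f_zu_z^-\bigr)
 +O(\eps)\,|f_z|^2\bigl(|u_z^+|+|u_z^-|\bigr)^2\Bigr].
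\]
Given the past, the terms on one time level are independent, except that mirror
vertices give equal terms when $\beta\ne2$. So the bracket is $m$ times the sum of
these variances, plus a contribution from the axis. That contribution has expectation
at most $Ch\int_0^T(\eps^2+s)^{-1}ds$, which tends to zero.

Partition $\mathbb Z^2$ into $L\times L$ squares. Fix $(s,y)$ with $s>0$, and consider
the square whose cells contain this point. By \eqref{eq:rec}, \eqref{eq:bdg} and Lemma
\ref{lem:mom}, $u$ changes along a line of the square by $O(\sqrt{\eps L})=o(1)$ in
$L^q$. Up to this error, $u_z^+$ depends only on $i$ and $u_z^-$ only on $j$. Hence
the average of $\tr(f_zu_z^+f_zu_z^-)$ over the square equals
$\tr(f(y)u^+f(y)u^-)+o(1)$ in $L^1$, where $u^\pm$ are the averages of $u$ over the
$L$ edges entering the square in each direction. By Lemma \ref{lem:avg}, both $u^\pm$
may be replaced by $Z^\eps(s,y)$. Dominated convergence, with the bound
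$C(\Phi^0)^2$, shows that the bracket of $M^\eps(f)$ at time $t$ differs from
$m\int_0^tQ(Z^\eps_s,f)\,ds$ by $o(1)$ in $L^1$.

We can now pass to the limit. The bounds \eqref{eq:iso} and \eqref{eq:Zbound} give
uniform integrability, and they make the contribution of small times uniformly small.
Using \eqref{eq:bdry}, we conclude that
\[
 M_t(f)=\la Z_t,f\ra-\la\mu,f\ra
 -\frac12\int_0^t\Bigl(\la Z_s,f''\ra+\sigma\tr\bigl(f(0)Z(s,0)\bigr)\Bigr)ds
\]
is a continuous martingale in the filtration of $Z$. It starts from zero and has
bracket $m\int_0^tQ(Z_s,f)\,ds$.

We recover the noise as in \cite{KS}. By the formula for the bracket, the martingales
$M_t(f)$ extend to a mirror symmetric martingale measure $M$ with Hermitian values.
On $\R$ (on $x>0$ if $\beta\ne2$) it is orthogonal, with covariance
$|\Lambda f|^2dx\,ds$, where $\Lambda f=Z^{1/2}fZ^{1/2}$. Let $\Lambda^+$ be the
pseudo-inverse of the self-adjoint operator $\Lambda$, and let $W'$ be an independent
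standard noise. By L\'evy's theorem, $W=\Lambda^+M+(1-\Lambda^+\Lambda)W'$ is a
standard noise, and $M=\Lambda W$.

The time-dependent test functions $p^0_{t-s}*f$ now give
\begin{equation}\label{eq:free}
 Z(t,x)=p^0_t*\mu(x)+\frac\sigma2\int_0^tp^0_{t-s}(x)Z(s,0)\,ds
 +\int_0^t\!\!\int_\R p^0_{t-s}(x-y)\,M(ds,dy).
\end{equation}
Let $\tilde Z$ be the right-hand side of \eqref{eq:mild}. By \eqref{eq:kernel} and
the stochastic Fubini theorem, $\tilde Z$ also solves \eqref{eq:free}, with the same
$M$. The function $\rho(t)=\E|Z(t,0)-\tilde Z(t,0)|$ is $O(t^{-1/2})$ and satisfies
$\rho(t)\le C\int_0^t(t-s)^{-1/2}\rho(s)\,ds$. Iteration gives $\rho=0$. Then
\eqref{eq:free} gives $Z=\tilde Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wp}]
If $\mu=0$, then $\E Z=0$ and the only solution is zero. Otherwise, existence follows
from tightness and Lemma \ref{lem:limit}, with the input (S).

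For uniqueness, let $0=t_0<t_1<\dots<t_k$, and let $\mu_1,\dots,\mu_k$ be finitely
supported data. Fix one solution $Y$ with datum $\mu_k$. Apply Lemma \ref{lem:dual}
with $a=t_{k-1}$, $b=t_k$ and $H=\prod_{i<k}e^{-\la Z_{t_i},\mu_i\ra}$. It expresses
$\E\prod_{i\le k}e^{-\la Z_{t_i},\mu_i\ra}$ through the law of $Y$ and the law of
$(Z_{t_0},\dots,Z_{t_{k-1}})$. These Laplace transforms determine the joint law of the
continuous, positive semidefinite, mirror symmetric fields $Z_{t_1},\dots,Z_{t_k}$.
Induction on $k$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
Use the input (W). By Lemma \ref{lem:limit} and Theorem \ref{thm:wp}, $Z^\eps$
converges in distribution, locally uniformly, to the narrow wedge solution.

The rows of $\sqrt\eps\,g_{k,l}\Psi_{k,l}$ are the rows on the edges leaving the
rectangle $[1,k]\times[1,l]$. Let $e_n$ be the right-moving edge leaving $(k-n,l)$,
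and let $e_n'$ be the left-moving edge leaving $(k,l-n)$. Since $h=4\eps^2$, the
left-hand side of \eqref{eq:conv} equals
\[
 \sum_{n=0}^{k-1}\eps\gamma^{1-n}u_{e_n}+\sum_{n=0}^{l-1}\eps\gamma^{1-n}u_{e_n'} .
\]
Lemma \ref{lem:mom} gives $\|u_e\|\le C/\eps$, so the terms with $n>\eps^{-3/2}$ are
negligible. The locations of the remaining edges tend to $(t,x)$. In each sum the
weights are $O(\eps)$, and their total tends to $\frac12$. By Lemma \ref{lem:avg}, the
whole expression differs from $Z^\eps(t,x)$ by $o(1)$ in every $L^q$. This proves the
joint convergence, and \eqref{eq:Zbound} gives the bound on the moments.
\end{proof}

\end{document}
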